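\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainresult}{Theorem}
\newtheorem{mainaddendum}[mainresult]{Addendum}
\newtheorem{maincorollary}[mainresult]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{mainremark}[mainresult]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\alph*)}}

\newcommand{\R}{\mathbb R}
\newcommand{\Wu}{W^{u}}
\newcommand{\Ws}{W^{s}}
\newcommand{\Wsl}{W^{s}_{\mathrm{loc}}}
\newcommand{\ds}{d^{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\id}{\mathrm{id}}

\title{Ratner's theorems for the horocycle flows of three-dimensional Anosov flows}
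\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The strong unstable foliation of a mixing Anosov flow on a 3-manifold, parametrized by Margulis length, is a uniquely ergodic horocycle flow. We prove Ratner's rigidity, joining and equidistribution theorems for the horocycle flows of all $C^\infty$ mixing Anosov flows in dimension three. No invariant volume or contact form is assumed. In particular, the measurable isomorphism class of the horocycle flow determines the Anosov flow up to topological conjugacy and rescaling of time. This is the measurable counterpart of recent topological theorems of Burniol Clotet and Gogolev.
\end{abstract}

\section{Results}

Call a flow $X^t\colon M\to M$ \emph{admissible} if it is a $C^\infty$ topologically mixing Anosov flow on a closed 3-manifold and its strong unstable foliation $\Wu$ is oriented. Moving each point along its leaf by Margulis length $s$ defines the \emph{horocycle flow} $h_s=h^X_s$. It is unique up to a constant factor in $s$, which we fix arbitrarily, and
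\[
 X^t\circ h_s=h_{e^{\ent(X)t}s}\circ X^t,
\]
where $\ent(X)$ is the topological entropy. The only invariant probability measure of $h_s$ is the measure of maximal entropy $\mu_X$ of $X^t$. We ask how much of $X^t$ is remembered by $(h^X_s,\mu_X)$ as an abstract measure-preserving flow.

For geodesic flows of hyperbolic surfaces the answer is due to Ratner. She proved that isomorphisms~\cite{R82} and joinings~\cite{R83} of horocycle flows are algebraic, and that every orbit in a product equidistributes in a homogeneous set~\cite{R91}. Two lines of work carry this beyond the homogeneous setting. In the first, one is given a \emph{homeomorphism} which matches the strong unstable foliations. Marcus~\cite{M83} and Abe~\cite{Abe} deduced a conjugacy for negatively curved surfaces, Burniol Clotet~\cite{BC} did so for all transitive Anosov flows in dimension three, and Gogolev~\cite{Gog} for several classes in higher dimension. The second line keeps Ratner's measurable setting. Feldman and Ornstein~\cite{FO} proved the isomorphism theorem for geodesic flows of negatively curved surfaces, and Dong, Kanigowski and Wei~\cite{DKW} obtained disjointness results for the same flows. These arguments use the controlled shearing of horocycles provided by the contact structure. As far as we know, joinings have not been classified in variable curvature, and the isomorphism problem for general Anosov flows has been open. We settle both questions in dimension three.

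\begin{mainresult}\label{thm:rigidity}
Let $X^t\colon M\to M$ and $Y^t\colon N\to N$ be admissible flows. Let $\varphi\colon N\to M$ be a measurable map such that $\varphi\circ h^Y_s=h^X_s\circ\varphi$ holds $\mu_Y$-almost everywhere for each $s$. Then $\varphi=h^X_c\circ\psi$ almost everywhere, where $c\in\R$ and $\psi\colon N\to M$ is a finite covering map with
\[
 \psi\circ Y^t=X^{\lambda t}\circ\psi,\qquad t\in\R,\quad \lambda=\ent(Y)/\ent(X).
\]
If $\varphi$ is a measurable isomorphism, then $\psi$ is a homeomorphism.
\end{mainresult}

Given admissible flows $X_i^t\colon M_i\to M_i$, we also write $h_s$ for the diagonal horocycle flow on $\prod M_i$. By unique ergodicity, its invariant probability measures are the joinings of the factors. A \emph{correspondence} is a closed connected set $C\subset\prod M_i$, invariant under $h_s$ and under $\prod X_i^{t/\ent(X_i)}$, whose projections to the $M_i$ are finite covering maps. Thus $C$ is a common finite cover of the rescaled Anosov flows. It carries a unique $h_s$-invariant probability measure $\mu_C$. For a single factor, $C=M_i$. A \emph{translation} is a map of the form $\prod h^{X_i}_{c_i}$.

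\begin{mainresult}\label{thm:joinings}
Every ergodic joining of the horocycle flows of two admissible flows is either the product measure or a translate of $\mu_C$ for a correspondence $C$.
\end{mainresult}

The classification extends to any number of factors and to individual orbits.

\begin{mainresult}\label{thm:products}
Let $X_1^t,\dots,X_k^t$ be admissible flows and let $x\in M_1\times\dots\times M_k$. There are a partition of $\{1,\dots,k\}$ into blocks $B$, correspondences $C_B\subset\prod_{i\in B}M_i$ and a translation $\mathbf h$ such that
\[
 \overline{\{h_sx:s\geq0\}}=\mathbf h\Bigl(\prod_BC_B\Bigr),
 \qquad
 \frac1L\int_0^L\delta_{h_sx}\,ds\longrightarrow\mathbf h_*\Bigl(\prod_B\mu_{C_B}\Bigr).
\]
In particular, every ergodic joining has this form.
\end{mainresult}

Gogolev~\cite{Gog} asks whether the failure of local $su$-non-degeneracy (see Definition~\ref{def:temporal}) forces joint integrability of the strong foliations. A first step of our proof shows that it does for smooth flows in dimension three.

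\begin{mainaddendum}\label{add:su}
Every $C^\infty$ topologically mixing Anosov flow on a closed 3-manifold is locally $su$-non-degenerate.
\end{mainaddendum}

We give two applications. The second is Sarnak's conjecture for these flows. In constant curvature it is due to Bourgain, Sarnak and Ziegler~\cite{BSZ}.

\begin{maincorollary}\label{cor:surfaces}
Let $S_1,\dots,S_k$ be closed oriented surfaces with $C^\infty$ metrics of negative curvature, no two of which have homothetic finite covers. Then the product of their horocycle flows is minimal and uniquely ergodic.
\end{maincorollary}

\begin{maincorollary}\label{cor:mobius}
Let $X^t\colon M\to M$ be admissible and let $\operatorname{Mob}$ be the M\"obius function. For every $f\in C^0(M)$ and every $x\in M$,
\[
 \frac1L\sum_{n\leq L}\operatorname{Mob}(n)f(h_nx)\longrightarrow0.
\]
\end{maincorollary}

\begin{mainremark}
Mixing cannot be weakened to transitivity. The horocycle flow of a constant roof suspension is a family of linear flows on tori, and it commutes with any measurable family of translations of these tori. Some parametrization of the leaves must also be fixed, since all aperiodic ergodic flows are measurably orbit equivalent. We treat only the Margulis parametrization.
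\end{mainremark}

\subsection*{Comments on the proof}
Sections~\ref{ss:slow} and~\ref{ss:finite} follow Ratner's shearing argument~\cite{R82,R83}, and Section~\ref{ss:stable} is in the spirit of~\cite{R82,FO}. There are two new difficulties. First, the temporal distance of a general flow oscillates, and we need to control it for \emph{every} pair of nearby points. We use a version of the templates of Tsujii and Zhang~\cite{TZ}; see also~\cite{EPZ,GLRH}. If the template is not rough, we identify the temporal distance with a multiple of the SRB measure. This is a dissipative analogue of the alternative of Foulon and Hasselblatt~\cite{FH}. Second, nothing like the commutation relations of $\mathrm{SL}_2(\R)$ is available to make a joining continuous along stable leaves. We obtain continuity by blowing up the temporal distances of the two flows together. The idea of reading a map off from matching temporal distances comes from Gogolev and Rodriguez Hertz~\cite{GRH}, who start with a continuous conjugacy.

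\section{Preliminaries}

From now on time is rescaled so that all flows have entropy $1$. Then $X^th_s=h_{e^ts}X^t$, so the two flows generate an action of the affine group. We write $E^s,E^u$ for the strong bundles and $\ds$ for the distance along strong stable leaves.

\begin{theorem}[Plante~\cite{Plante}, Theorems 1.8 and 3.7]\label{thm:plante}
A transitive Anosov flow on a closed 3-manifold is topologically mixing if and only if $\Ws$ and $\Wu$ are not jointly integrable. In that case both foliations are minimal.
\end{theorem}

It follows that the lift of an admissible flow to a connected finite cover is admissible.

\begin{theorem}[Margulis~\cite{Margulis}, Marcus~\cite{M75,M77}]
The horocycle flow of an admissible flow is continuous, minimal and uniquely ergodic. Both $h_s$ and $X^t$ are mixing with respect to $\mu_X$. The conditional measures of $\mu_X$ on strong leaves are equivalent to the Margulis measures $m^s,m^u$, which are non-atomic and have full support. In the local coordinates $(s,t,x')\mapsto h_sX^tx'$, $x'\in\Wsl(x)$, the measure $\mu_X$ is equivalent to $ds\,dt\,dm^s$.
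\end{theorem}

\begin{definition}\label{def:temporal}
For $x'\in\Ws(x)$ and $s$ near $0$, define continuous functions $\alpha$ and $\Delta_{x,x'}$, vanishing at $0$, by
\[
 h_{\alpha(s)}x'\in X^{\Delta_{x,x'}(s)}\Ws(h_sx),
\]
using weak stable holonomy along the stable arc from $x$ to $x'$. We call $\Delta_{x,x'}$ the \emph{temporal distance}. The flow is \emph{locally $su$-non-degenerate}~\cite{Gog} if $\Delta_{x,x'}$ does not vanish identically near $0$ when $x'\neq x$.
\end{definition}

The function $\Delta_{x,x'}$ is defined on any given compact interval once $\ds(x,x')$ is small. There it is bounded by a positive power of $\ds(x,x')$, since the foliations are H\"older. The holonomy rule for Margulis measures and flow invariance give
\begin{equation}\label{eq:scaling}
 \alpha'=e^{\Delta_{x,x'}},\qquad \Delta_{X^tx,X^tx'}(s)=\Delta_{x,x'}(e^{-t}s).
\end{equation}
For fixed $s$, the function $x'\mapsto\Delta_{x,x'}(s)$ is the temporal distance of the pair $(x,h_sx)$ for the reversed flow.

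\begin{definition}
A point $z$ near $x$ is uniquely written as $z=h_cX^\tau x'$ with $x'\in\Wsl(x)$ and $c,\tau$ small. Put $\sigma(x,z)=c$. The \emph{shear} of the pair is $\sigma_{x,z}(s)=\sigma(h_sx,h_sz)$.
\end{definition}

If $z$ is close enough to $x$ and $s\in[0,1]$, then \eqref{eq:scaling} gives
\begin{equation}\label{eq:shear}
 h_sz\in h_{\sigma_{x,z}(s)}X^{\tau+\Delta_{x,x'}(s)}\Wsl(h_sx),
 \qquad
 \sigma_{x,z}(s)=c+\int_0^s\bigl(1-e^{\tau+\Delta_{x,x'}}\bigr).
\end{equation}

We fix an adapted metric and use the non-stationary linearization~\cite{KL}. This is a family of oriented $C^\infty$ parametrizations $\gamma_x\colon\R\to\Wu(x)$ with $\gamma_x(0)=x$ and $|\gamma_x'(0)|=1$, continuous in $x$ in the $C^\infty$ topology, in which the flow acts linearly:
\[
 X^{-t}\gamma_x(u)=\gamma_{X^{-t}x}(\lambda_t(x)u).
\]
Two such parametrizations of the same leaf differ by an affine map. Define the homeomorphism $u_x\colon\R\to\R$ by $\gamma_x(u_x(s))=h_sx$. We regard a function on the leaf as a function of either $s$ or $u$. \emph{Smoothness always refers to $u$, and null sets always refer to $s$.}

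The SRB measure $\mu^+$ has full support, gives no mass to weak leaves, and has conditional measures proportional to $du$ on unstable plaques. The next statement says that it spans the Ruelle resonant states at zero.

\begin{theorem}[\cite{BL,GGHW}; see also \cite{CP}]\label{thm:srb}
For a transitive $C^\infty$ Anosov flow on a closed oriented manifold, every invariant distributional form of top degree whose wave front set lies in the annihilator of $\R X\oplus E^u$ is a constant multiple of $\mu^+$.
\end{theorem}

\section{The temporal distance at small scales}\label{sec:temporal}

In this section $X^t$ is a $C^\infty$ mixing Anosov flow on a closed 3-manifold. We pass to a finite cover on which $E^s$ and $E^u$ are oriented. This does not change temporal distances, and later we apply the results to lifts of points without comment. The results also apply to the reversed flow.

Let $\theta$ be the continuous invariant 1-form with $\theta(X)=1$ and kernel $E^s\oplus E^u$. Fix a smooth vector field $V$ transverse to $\R X\oplus E^u$, with flow $V^b$, and put $\vartheta=\theta(V)$. Fix $R>0$; constants may depend on it. We use the charts
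\[
 (u,b,\tau)\longmapsto X^\tau V^b\gamma_x(u),\qquad |u|\leq3R,\quad |b|,|\tau|\text{ small}.
\]
For $x'\in\Wsl(x)$ let $b(x,x')$ be the second coordinate of $x'$. Then $|b(x,x')|\asymp\ds(x,x')$.

\begin{lemma}\label{lem:expansion}
There are an integer $k_0$, constants $C_k$, and positive smooth functions $\beta_x$ on $[-R,R]$, continuous in $x$ in the $C^\infty$ topology, such that the \emph{templates} $F_x=\beta_x\cdot(\vartheta\circ\gamma_x)$ have the following properties.
\begin{enumerate}
\item As a function of $u\in[-R,R]$,
\begin{equation}\label{eq:expansion}
 \Delta_{x,x'}=p+b(x,x')\bigl(S+F_x+o(1)\bigr)
\end{equation}
uniformly as $\ds(x,x')\to0$. Here $p$ is a polynomial of degree less than $k_0$ and $\|S\|_{C^k}\leq C_k$ for all $k$; both depend on $(x,x')$.
\item For $n\geq1$ and $\lambda_n=\lambda_n(x)$ we have
\[
 F_x(u)=A_nF_{X^{-n}x}(\lambda_nu)+H_n(u),
\]
where $A_n\in\R$, $H_n$ is smooth, and $|A_n|\lambda_n^k\leq1$, $|H_n^{(k)}|\leq C_k$ for $k\geq k_0$.
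\end{enumerate}
\end{lemma}

\begin{proof}
Put $x_n=X^{-n}x$. The time-one map preserves the $u$-axes and commutes with the flow. From the chart at $x_n$ to the chart at $x_{n-1}$ it therefore has the form
\[
 (u,b,\tau)\longmapsto\Bigl(\frac{\lambda_{n-1}}{\lambda_n}u+bf_n(u,b),\ \ b\,g_n(u,b),\ \ \tau+b\,r_n(u,b)\Bigr).
\]
The functions $f_n$, $\log g_n$, $r_n$ are uniformly bounded in every $C^k$. Define
\[
 \beta_x(u)=\prod_{n\geq1}\frac{g_n(\lambda_nu,0)}{g_n(0,0)}.
\]
Let $x_n'=X^{-n}x'$ and $d_n=\ds(x_n,x_n')$. Choose $A,\chi>0$ such that $d_n\leq e^Ad_{n-1}$, $g_n\geq e^{-A}$ and $\lambda_n\leq e^{-\chi n}$. Put $\kappa_0=\chi/(2A)$ and take $k_0\geq1+1/\kappa_0$.

Let $m$ be the last index for which $d_m$ is below a small fixed constant. Then $d_m\asymp1$ and $\sum_{n\leq m}d_n\leq C$. By bounded distortion, $\lambda_n':=\lambda_n(x')\asymp\lambda_n$ for $n\leq m$. In the chart at $x_n$, $n\leq m$, write
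\[
 \gamma_{x_n'}(v)=(U_n(v),B_n(v),T_n(v)),\qquad |v|\leq2R.
\]
These functions are uniformly bounded in every $C^k$. Also $|B_m|\asymp1$, because distinct weak unstable plaques are disjoint. Let $\hat f_n,\hat g_n,\hat r_n$ be the compositions of $f_n,g_n,r_n$ with $(U_n,B_n)$. Iterating the time-one map gives
\begin{align*}
 B_0(v)&=B_m(\lambda_m'v)\prod_{n=1}^m\hat g_n(\lambda_n'v),\\
 T_0(v)&=T_m(\lambda_m'v)+\sum_{n=1}^m(B_n\hat r_n)(\lambda_n'v),\\
 U_0(v)&=\lambda_m^{-1}U_m(\lambda_m'v)+\sum_{n=1}^m\lambda_{n-1}^{-1}(B_n\hat f_n)(\lambda_n'v).
\end{align*}
By the first formula, all derivatives of $\log|B_0|$ are uniformly bounded, and $B_0/B_0(0)-\beta_x\to0$ uniformly as $d_0\to0$. The same formula started at $n$ gives $\|B_n\|_{C^k}\leq C_kd_n$. The other two formulas now give, for $k\geq1$,
\begin{equation}\label{eq:derivatives}
 |T_0^{(k)}|+|U_0^{(k)}|\leq C_k\sum_{n\leq m}d_n\lambda_n^{k-1}\leq C_k'\,d_0^{\,\min\{1,\kappa_0(k-1)\}}.
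\end{equation}
For $k\geq2$ the last step uses $d_n\leq(d_0e^{An})^{\min\{1,\kappa_0(k-1)\}}$.

Each term of the $k$-th derivative of a composition $f\circ g$ is a multiple of $(f^{(j)}\circ g)\prod_{i=1}^jg^{(k_i)}$ with $(j-1)+\sum(k_i-1)=k-1$. Moreover $U_0'\to1$ uniformly as $d_0\to0$. By induction on $k$, bounds of the form \eqref{eq:derivatives} therefore hold for $U_0^{-1}$, and then for $T=T_0\circ U_0^{-1}$. In particular $|T^{(k)}|\leq C_kd_0$ for $k\geq k_0$. Taylor's formula gives $T=p+b(x,x')S$ with $p$ and $S$ as in the statement.

With $B=B_0\circ U_0^{-1}$, the leaf of $x'$ is the graph $(u,B(u),T(u))$. The strong stable leaf of $(u,0,0)$ has a tangent vector $(*,1,-\vartheta(\gamma_x(u)))$. It meets the weak unstable plaque of $x'$ at a point with first coordinate $u'=u+O(d_0)$. Hence
\[
 \Delta_{x,x'}=T(u')+\vartheta(\gamma_x(u))B(u')+O(d_0^2).
\]
Since $T'\to0$ uniformly as $d_0\to0$, replacing $u'$ by $u$ costs $o(d_0)$. This proves (a).

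For (b), invariance of $E^s$ means that
\[
 g_1(v,0)\,\vartheta(\gamma_x(u))=\vartheta(\gamma_{x_1}(v))-r_1(v,0),\qquad v=\lambda_1u.
\]
Equivalently, $g_1(0,0)F_x(u)=F_{x_1}(v)-\beta_{x_1}(v)r_1(v,0)$. Iterate this relation, noting that $e^{An}\lambda_n^k\leq e^{-\chi n}$ for $k\geq k_0$.
\end{proof}

\begin{definition}
The flow is \emph{rough} if the restriction of $\vartheta$ to a strong unstable leaf never agrees with a smooth function on a set of positive measure.
\end{definition}

For a rough flow no template agrees with a smooth function on a set of positive measure. For the remaining flows there is an exact formula. Let $\hat\mu^+=\iota_X\mu^+$ be the measure induced by $\mu^+$ on transversals to the flow.

\begin{proposition}\label{prop:srb}
If the flow is not rough, then $d\theta=c\,\hat\mu^+$ for a constant $c\neq0$. Consequently, up to a fixed non-zero factor, $\Delta_{x,x'}(s)$ is the oriented $\hat\mu^+$-area of the rectangle of orbits spanned by $x$, $x'$ and $h_sx$.
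\end{proposition}

\begin{proof}
The points with dense forward $X^1$-orbit form a set of full $\mu_X$-measure which is a union of weak stable leaves. So they have full measure in every strong unstable leaf. Hence there is such a point $w$ for which $F_w$ agrees with a smooth function $S$ on a set of density one at $0$.

Apply Lemma~\ref{lem:expansion}(b) at $X^nw$. It shows that $F_{X^nw}$ agrees with $S_n=A_nS(\lambda_n\,\cdot)+H_n$ outside a set whose measure tends to zero. The derivatives of $S_n$ of each order $k\geq k_0$ are bounded uniformly in $n$. So are its values at some $k_0$ uniformly separated points. Thus $S_n$ is bounded in every $C^k$. Since the orbit of $w$ is dense, all templates are smooth, with uniform bounds. It follows that $\theta$ is smooth along the weak unstable leaves, with bounded derivatives.

Volume has smooth conditional densities on weak unstable plaques, also with uniform bounds~\cite{LMM}. Integrating by parts along the plaques, we see that the localized Fourier transform of $\theta$ decays rapidly in each codirection which does not annihilate $\R X\oplus E^u$. So the wave front set of $\theta$ lies in the annihilator.

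Take a smooth 1-form $\theta_0$ with $\theta_0(X)=1$ and put $\Theta=\theta_0\wedge d\theta$. Since $\iota_Xd\theta=0$, we have $\iota_X\Theta=d\theta$ and $\mathcal L_X\Theta=dd\theta=0$. Theorem~\ref{thm:srb} gives $\Theta=c\mu^+$, that is, $d\theta=c\,\hat\mu^+$.

In a chart we have $\theta=d\tau+\eta$, where $\eta$ is a continuous 1-form in $(u,b)$. As $\theta$ vanishes on strong leaves, the temporal distance is, up to sign, the integral of $\eta$ around the rectangle. The boundary of the rectangle is piecewise smooth and $\hat\mu^+$-null, so Stokes' formula holds by mollification. Finally, $c=0$ would give joint integrability, contrary to Theorem~\ref{thm:plante}.
\end{proof}

Below, $\|\cdot\|_I$ is the supremum over $s\in I$.

\begin{proposition}\label{prop:compact}
Let $I$ be a non-degenerate compact interval containing $0$, and suppose that $0<\ds(x_n,x_n')\to0$. Then $\Delta_n=\Delta_{x_n,x_n'}$ is not identically zero on $I$ for large $n$. A subsequence of $\Delta_n/\|\Delta_n\|_I$ converges uniformly on $I$ to a function all of whose level sets are null. If the flow is rough, then also $\|\Delta_{x,x'}\|_I\geq c_I|b(x,x')|$ for small $\ds(x,x')$, where $c_I>0$.
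\end{proposition}

\begin{proof}
It suffices to argue along subsequences, so let $x_n\to x$. Take $R$ large enough to cover $I$. Suppose first that the flow is not rough. Proposition~\ref{prop:srb} and the form of the conditional measures of $\mu^+$ give $\Delta_n=a_n(u+o(1))$ with $a_n\neq0$, and we are done.

If the flow is rough, divide \eqref{eq:expansion} by $\|p_n\|_I+|b(x_n,x_n')|$. A subsequence converges uniformly to $p+\rho(S+F_x)$, where $p$ is a polynomial, $S$ is smooth, and $\|p\|_I+|\rho|=1$. If $\rho\neq0$, the level sets are null by roughness. If $\rho=0$, the limit is a non-zero polynomial vanishing at $0$, and its level sets are finite. In both cases the limit is non-zero, which gives the other assertions.
\end{proof}

\begin{proof}[Proof of Addendum~\ref{add:su}]
If $x'\neq x$ and $\Delta_{x,x'}$ vanishes near $0$, then $\Delta_{X^tx,X^tx'}$ vanishes on $[0,1]$ for large $t$. This contradicts Proposition~\ref{prop:compact}.
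\end{proof}

We also need to blow up the temporal distance along a whole stable leaf at once. Let $B_x\colon\Ws(x)\to\R$ be the linearizing coordinate of the stable leaf. If $t_n\to\infty$, then there are numbers $j_n\neq0$ such that
\begin{equation}\label{eq:jn}
 b(X^{t_n}x,X^{t_n}x')=j_n\bigl(B_x(x')+o(1)\bigr),\qquad x'\in\Ws(x).
\end{equation}

\begin{lemma}\label{lem:blowup}
Suppose that $t_n\to\infty$ and $X^{t_n}x\to\bar x$. There are $a_n>0$ such that, along a subsequence, the functions
\[
 D_n(x',s)=a_n^{-1}\Delta_{x,x'}(e^{-t_n}s)
\]
converge locally uniformly on $\Ws(x)\times[0,1]$. Regard the limit as a continuous map $D\colon\Ws(x)\to C^0[0,1]$. Then $D(x)=0$, we have $D(x')\neq0$ for $m^s$-almost every $x'$, and one of the following holds:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $D$ is injective, and some neighborhood of $0$ has relatively compact preimage;
\item the flow is rough, and every $D(x')$ is a polynomial in $u_{\bar x}$.
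\end{enumerate}
\end{lemma}

\begin{proof}
Choose $a_n$ so that $\sup|D_n|=1$ on $J_1\times[0,1]$, where $J_1$ is the stable arc of radius one about $x$. Let $J\supset J_1$ be a compact stable arc. Apply Proposition~\ref{prop:compact} to the reversed flow and the pairs $(x,h_sx)$. It shows that, for small $s>0$, the functions $x'\mapsto\Delta_{x,x'}(s)$ have comparable suprema on $J$ and $J_1$, and are equicontinuous after normalization. Hence the $D_n$ are bounded on $J\times[0,1]$ and equicontinuous in $x'$. By \eqref{eq:scaling} and Proposition~\ref{prop:compact} for $X^t$, they are equicontinuous in $s$. So we can extract a limit $D$, and it is not identically zero. Whenever $D(\cdot,s)$ is not identically zero, its level sets are $m^s$-null, again by the proposition for the reversed flow. This gives $D(x')\neq0$ almost everywhere.

If the flow is not rough, Proposition~\ref{prop:srb} shows that $D(\cdot,1)$ is monotone and $|D(x',s)|\leq|D(x',1)|$. So $D(\cdot,1)$ has null level sets and is strictly monotone. This gives (i).

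If the flow is rough, then $j_n/a_n$ is bounded by the last assertion of Proposition~\ref{prop:compact}. Assume that $j_n/a_n\to\rho$. If $\rho=0$, then \eqref{eq:expansion} gives (ii). Otherwise \eqref{eq:expansion} shows that $D(x')-\rho B_x(x')F_{\bar x}$ is smooth. Since $F_{\bar x}$ is not smooth, $D$ is injective. Moreover $\|D(x')\|\geq c_{[0,1]}|\rho B_x(x')|$, and (i) follows.
\end{proof}

\section{Proofs}

In this section we prove Theorems~\ref{thm:rigidity} and~\ref{thm:joinings}. We first show that a non-product joining has finite fibers and that, after a translation, it is invariant under the Anosov flows. Next we show that it respects stable leaves and most temporal distances. Section~\ref{sec:temporal} then yields continuity on one stable arc, and minimality spreads this over the manifold.

\subsection{Slow divergence}\label{ss:slow}

Here $X^t$ is any admissible flow.

\begin{lemma}\label{lem:shearcompact}
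If $0<d(x_n,z_n)\to0$, then $\sigma_n=\sigma_{x_n,z_n}$ is not identically zero on $[0,1]$ for large $n$. A subsequence of $\sigma_n/\|\sigma_n\|_{[0,1]}$ converges uniformly to a function with null zero set.
\end{lemma}

\begin{proof}
Divide the formula for the shear in \eqref{eq:shear} by $|c_n|+|\tau_n|+\|\Delta_n\|_{[0,1]}>0$. By Proposition~\ref{prop:compact}, a subsequence converges to $c-\int_0^s(\tau+\rho f)$, where $|c|+|\tau|+\rho=1$ and $f$ is continuous with null level sets. This limit is either a non-zero constant or a $C^1$ function whose derivative is non-zero almost everywhere.
\end{proof}

\begin{lemma}\label{lem:slow}
There are $\delta_1>0$ and a non-decreasing function $\varpi$, with $\varpi(r)\to0$ as $r\to0$, such that the following hold.
\begin{enumerate}
\item If $L\geq1$ and $d(h_sx,h_sz)\leq\delta_1$ on $[0,L]$, then
\[
 d(X^{-t}x,X^{-t}z)\leq\varpi\bigl(e^{-t}\|\sigma_{x,z}\|_{[0,L]}\bigr),\qquad0\leq t\leq\log L.
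\]
In particular, if the hypothesis holds for all $L$, then $z\in\Wu(x)$.
\item Let $L_n\to\infty$ and $0<\delta\leq\max_{[0,L_n]}d(h_sx_n,h_sz_n)\leq\delta_1$. There is a continuous function $\phi$ on $[0,1]$ with null zero set such that, along a subsequence,
\[
 \max_{s\in[0,L_n]}d\bigl(h_sz_n,\,h_{s+\phi(s/L_n)}x_n\bigr)\longrightarrow0.
\]
\item For $\eps>0$ and $0<\delta\leq\delta_1$ there is $\delta'>0$ with the following property. If $d(h_sx,h_sz)<\delta'$ on a subset of $[0,L]$ of measure greater than $\eps L$, then $d(h_sx,h_sz)<\delta$ on all of $[0,L]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{lem:shearcompact} there is $\eps_0>0$ such that $\sigma_{x,z}$ is defined and not identically zero on $[0,1]$ when $0<d(x,z)\leq\eps_0$. By compactness, these pairs satisfy $d(x,z)\leq\varpi(\|\sigma_{x,z}\|_{[0,1]})$ for a suitable $\varpi$. Choose $\delta_1<\eps_0$ so small that $\varpi(|\sigma(x,z)|)<\eps_0/2$ when $d(x,z)\leq\delta_1$. Now increase $t$ from $0$ to $\log L$. As long as $d(X^{-t}x,X^{-t}z)\leq\eps_0$, uniqueness of local product coordinates gives
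\[
 \sigma_{X^{-t}x,X^{-t}z}(s)=e^{-t}\sigma_{x,z}(e^ts),\qquad s\in[0,1].
\]
This implies the stated bound, which is less than $\eps_0/2$. So the distance never reaches $\eps_0$.

(b) Put $t_n=\log L_n$. By (a), $d(X^{-t_n}x_n,X^{-t_n}z_n)\to0$. Apply \eqref{eq:shear} to this pair and then apply $X^{t_n}$. We find that the flow and stable coordinates of $h_sz_n$ relative to $h_sx_n$ tend to zero uniformly on $[0,L_n]$. Hence $\|\sigma_{x_n,z_n}\|_{[0,L_n]}$ is bounded above and away from zero. By Lemma~\ref{lem:shearcompact} and the last displayed formula, a subsequence of $\sigma_{x_n,z_n}(L_n\,\cdot)$ converges to the required function $\phi$.

(c) If the conclusion fails, then each component $I$ of $\{s\in[0,L]:d(h_sx,h_sz)<\delta\}$ has an endpoint at which the distance equals $\delta$. It suffices to show that, for small $\delta'$, the distance is less than $\delta'$ on a proportion at most $\eps$ of any such interval. Suppose that there are counterexamples $I_n$ with $\delta_n'\to0$. By uniform continuity $|I_n|\to\infty$. Since $h_s$ has no periodic orbits, the function given by (b) then vanishes on a set of measure at least $\eps$. This is a contradiction.
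\end{proof}

\subsection{Finite fibers}\label{ss:finite}

Let $Y^t\colon N\to N$ be admissible and let $S_s$ be a continuous flow on a compact metric space $Z$. For a measure $\nu$ on $Z\times N$ put $\nu^c=(\id\times h_c)_*\nu$. Finite subsets of $N$ are compared in the Hausdorff metric.

\begin{lemma}\label{lem:finite}
Let $\nu$ be an ergodic measure for $S_s\times h_s$ which is not the product of its marginals.
\begin{enumerate}
\item We have $\nu^c\neq\nu$ for all $c\neq0$.
\item For some $\ell$, the conditional measure $\nu_z$ on $N$ is almost surely uniform on a set $\Psi(z)$ of $\ell$ points.
\item Let $\nu_j$ be measures of the same kind, with the same marginal on $Z$ and the same $\ell$. If their fibers $\Psi_j$ converge to $\Psi$ in measure, then for large $j$ we have $\nu_j=\nu^{c_j}$ for some $c_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Otherwise the $\nu_z$ are $h_c$-invariant. Their average $\mu_Y$ is $h_c$-ergodic, so $\nu_z=\mu_Y$ almost surely.

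(b) Take a set $K$ of positive $\nu$-measure on which the forward empirical measures converge uniformly to $\nu$. We claim that its fibers over $Z$ are finite. If not, there are $(z,y_n),(z,y_n')\in K$ with $0<d(y_n,y_n')\to0$. We cannot have $y_n'=h_cy_n$, since this gives $\nu^c=\nu$. By Lemma~\ref{lem:slow}(a), the two horocycles first reach distance $\delta_1$ at a finite time $L_n$, and $L_n\to\infty$.

Take $\phi$ from Lemma~\ref{lem:slow}(b) and $s_0\in(0,1)$ with $c=\phi(s_0)\neq0$. For small fixed $\eps$, the empirical measures of both points over $[s_0L_n,(s_0+\eps)L_n]$ converge to $\nu$. Letting $n\to\infty$ and then $\eps\to0$ gives $\nu^c=\nu$, contrary to (a). So the claim holds, and the $\nu_z$ have atoms with positive probability. The function $\nu_z(\{y\})$ is invariant, hence almost surely constant. This proves (b).

(c) Take $\delta'$ from Lemma~\ref{lem:slow}(c) for $\eps=1/(2\ell)$ and $\delta=\delta_1$. For large $j$, the sets $\Psi_j(z)$ and $\Psi(z)$ are $\delta'$-close with probability greater than $1/2$. Take a typical $z$ and $y\in\Psi(z)$. By the ergodic theorem there is $y'\in\Psi_j(z)$ such that $d(h_sy,h_sy')<\delta'$ on a set of times of upper density greater than $1/(2\ell)$. By Lemma~\ref{lem:slow}(c) and (a), $y'=h_cy$ for some $c$. The points $(z,y)$ and $(z,y')$ are generic for $\nu$ and $\nu_j$, so $\nu_j=\nu^c$.
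\end{proof}

For the rest of this section, $\nu$ is a non-product ergodic joining of the horocycle flows of $X^t\colon M\to M$ and $Y^t\colon N\to N$. Its fibers over $M$ are denoted by $\Psi(x)$, and $G^t=X^t\times Y^t$.

\begin{lemma}\label{lem:invariance}
Some translate $\nu^c$ is $G^t$-invariant.
\end{lemma}

\begin{proof}
The ergodic joining $G^t_*\nu$ has fibers $Y^t\Psi(X^{-t}x)$, which converge to $\Psi$ in measure as $t\to0$. By Lemma~\ref{lem:finite}(c), $G^t_*\nu=\nu^{c(t)}$ for small $t$, and hence for all $t$. Then $G^t_*\nu^a=\nu^{e^ta+c(t)}$. Since $a\mapsto\nu^a$ is injective, the affine maps $a\mapsto e^ta+c(t)$ commute. So they all fix the unique fixed point of the map with $t=1$.
\end{proof}

We now assume that $\nu$ is $G^t$-invariant. By~\cite[Proposition B.5]{Zimmer}, we can take $\Psi$ to be defined on a conull set $M'$ invariant under $X^t$ and $h_s$, and to be equivariant for both flows at every point of $M'$. All of this also holds with $M$ and $N$ exchanged.

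\subsection{Matching the temporal distances}\label{ss:stable}

\begin{lemma}\label{lem:stable}
For every $\eps>0$ there are a compact set $K\subset M'$ with $\mu_X(K)>1-\eps$ and numbers $\delta,\eta>0$ with the following property. Let $x,x'\in X^{[-1,1]}K$ satisfy $\ds(x,x')\leq\delta$, and let $y\in\Psi(x)$. Then exactly one point $y'\in\Psi(x')$ lies within $\eta$ of $y$, and $y'\in\Wsl(y)$.
\end{lemma}

\begin{proof}
There is $\kappa\in(0,1/2)$ such that
\begin{equation}\label{eq:window}
 \sup\bigl\{d(h_sX^Tx,h_sX^Tx'):T\geq0,\ 0\leq s\leq e^{\kappa T}\bigr\}\longrightarrow0
 \quad\text{as }\ds(x,x')\to0.
\end{equation}
Indeed, at time $(1-\kappa)T$ the stable distance is exponentially small in $T$. By the H\"older bound, so are the temporal distance and the shear on $[0,1]$. Applying $X^{\kappa T}$ multiplies the shear only by $e^{\kappa T}$.

By Lusin's theorem and two applications of the maximal ergodic inequality, we can choose compact sets $K\subset K_1\subset K_0\subset M'$, with $\mu_X(K)>1-\eps$, such that:
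\begin{itemize}
\item $\Psi$ is continuous on $K_0$;
\item for $x\in K_1$ and every $L>0$, we have $h_sx\in K_0$ for at least $3/4$ of the times $s\in[0,L]$;
\item for $x\in K$ and every $T>0$, we have $X^tx\in K_1$ for at least $1-\kappa/5$ of the times $t\in[0,T]$.
\end{itemize}
By equivariance, these properties persist when the three sets are replaced by their saturations $\tilde K\subset\tilde K_1\subset\tilde K_0$ under $X^{[-1,1]}$. Choose $\eta$ smaller than the scale of local product structure and such that the sets $\Psi(z)$, $z\in\tilde K_0$, are $3\eta$-separated.

Let $x,x',y$ be as in the statement. Call $T$ \emph{good} if $X^Tx,X^Tx'\in\tilde K_1$. For good $T$, both $h_sX^Tx$ and $h_sX^Tx'$ lie in $\tilde K_0$ for at least half of the times $s\in[0,e^{\kappa T}]$. By \eqref{eq:window}, their fibers are then as close as we wish, provided $\delta$ is small. So for some $y_T'\in\Psi(x')$ the points $h_sY^Ty$ and $h_sY^Ty_T'$ are that close for a proportion at least $1/(2\ell)$ of this interval. For small $\delta$, Lemma~\ref{lem:slow}(c) and (a) give
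\[
 d(Y^ty,Y^ty_T')\leq\eta,\qquad(1-\kappa)T\leq t\leq T.
\]
The interval $[(1-\kappa)T,(1-\kappa/2)T]$ contains a good time $T'$, because the bad times in $[0,T]$ have measure at most $2\kappa T/5$. Separation of the fiber over $X^{T'}x'$ gives $y_{T'}'=y_T'$. Repeating this, we extend the displayed inequality to all $t\in[0,T]$.

Separation of $\Psi(x')$ now shows that $y'=y_T'$ does not depend on $T$. The forward orbits of $y$ and $y'$ stay $\eta$-close, so the points lie on the same weak stable plaque. By continuity of $\Psi$ on $\tilde K_0$, their distance tends to zero along good times. Hence $y'\in\Wsl(y)$.
\end{proof}

For $\omega=(x,y)$ and $\omega'=(x',y')\in\Ws(x)\times\Ws(y)$, let $E_t(\omega,\omega')$ be the measure of the set of $s\in[0,1]$ for which the identity
\begin{equation}\label{eq:match}
 \Delta^X_{x,x'}(e^{-t}s)=\Delta^Y_{y,y'}(e^{-t}s)
\end{equation}
is false or undefined.

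\begin{lemma}\label{lem:matching}
There is a $\nu$-conull Borel set $\Omega$, contained in the graphs of both fiber maps, such that the sets $\Gamma_\omega=\Omega\cap(\Ws(x)\times\Ws(y))$ have the following properties for almost every $\omega=(x,y)$.
\begin{enumerate}
\item The projections of $\Gamma_\omega$ to $\Ws(x)$ and $\Ws(y)$ are $m^s$-conull.
\item For every $\omega'\in\Gamma_\omega$ we have $\frac1T\int_0^TE_t(\omega,\omega')\,dt\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the sets $K$ of Lemma~\ref{lem:stable} for a sequence $\eps\to0$, and put $f_K=\int_0^2\mathbf 1_{M\setminus K}\circ h_s\,ds$. Let $\Omega$ consist of the pairs with $y\in\Psi(x)$ for which $x$ is Birkhoff generic under $X^t$ for all the $\mathbf 1_K$ and $f_K$, and for which the same conditions hold with the factors exchanged.

(a) For almost every $x$ and $m^s$-almost every $x'\in\Ws(x)$, we have $\{x'\}\times\Psi(x')\subset\Omega$. If $\mu_X(K)>1/2$, the orbits of $x$ and $x'$ lie in $K$ simultaneously at arbitrarily large times. Lemma~\ref{lem:stable} then gives a point of $\Psi(x')\cap\Ws(y)$. The other projection is treated symmetrically.

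(b) Fix $K$. For large $t$, denote the time-$t$ images of the four points by $x_t,x_t',y_t,y_t'$. Let $\Delta$ and $\alpha$ be the functions of Definition~\ref{def:temporal} for $(x_t,x_t')$. For $s\in[0,1]$ put
\[
 z=h_sx_t,\qquad z'=X^{-\Delta(s)}h_{\alpha(s)}x_t',\qquad
 w=h_sy_t,\qquad w'=Y^{-\Delta(s)}h_{\alpha(s)}y_t'.
\]
Then $w\in\Psi(z)$, $w'\in\Psi(z')$, $\ds(z,z')\leq\delta$ and $d(w,w')\leq\eta$. If $h_sx_t$ and $h_{\alpha(s)}x_t'$ belong to $K$, Lemma~\ref{lem:stable} gives $w'\in\Wsl(w)$. By uniqueness of local product coordinates, this implies \eqref{eq:match}. Since $\alpha'$ is close to $1$, we obtain $E_t\leq f_K(x_t)+2f_K(x_t')$. The time average of the right side is at most $6\eps$.
\end{proof}

\subsection{Continuity on a stable arc}

Let $\mathcal R$ be the Borel set of pairs $(x,y)$ for which $u_y\circ u_x^{-1}$ is a $C^1$ diffeomorphism on some open interval. It is $h_s$-invariant, so $\nu(\mathcal R)$ is $0$ or $1$.

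\begin{lemma}\label{lem:linear}
If $\nu(\mathcal R)=1$, then $u_y\circ u_x^{-1}$ is linear for all $(x,y)\in\operatorname{supp}\nu$.
\end{lemma}

\begin{proof}
By $h_s$-invariance and Fubini's theorem, $u_y\circ u_x^{-1}$ has a non-zero derivative at $0$ for a set of pairs of positive measure. The corresponding function at $G^t(x,y)$ is obtained by rescaling the source and the target, and it magnifies a shrinking neighborhood of $0$ as $t\to\infty$. So the function is linear at each recurrent point of this set. Linearity is a closed and $h_s$-invariant condition, and $\nu$ is ergodic.
\end{proof}

\begin{proposition}\label{prop:continuity}
After possibly exchanging the two flows, there are an open stable arc $J\subset M$ and a continuous map $\xi\colon J\to N$ such that $\xi(x')\in\Psi(x')$ for $m^s$-almost every $x'\in J$.
\end{proposition}

\begin{proof}
Choose a compact set $K^*\subset\operatorname{supp}\nu$ of positive measure, disjoint from $\mathcal R$ if $\nu(\mathcal R)=0$. Fix $\omega=(x,y)$ which satisfies Lemma~\ref{lem:matching} and whose forward $G^t$-orbit visits $K^*$ with positive frequency. By part (a) of that lemma, there is a probability measure $P$ on $\Gamma_\omega$ such that, on each of the two leaves, $m^s$ is absolutely continuous with respect to the projection of $P$. By part (b), there are $t_n\to\infty$ with
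\[
 G^{t_n}\omega\longrightarrow(\bar x,\bar y)\in K^*,\qquad
 G^{t_n}\omega\in K^*,\qquad
 \int E_{t_n}(\omega,\omega')\,dP(\omega')\leq2^{-n}.
\]
Let $\Gamma$ be the set of $\omega'\in\Gamma_\omega\setminus\{\omega\}$ with $E_{t_n}(\omega,\omega')\to0$. Both projections of $\Gamma$ are $m^s$-conull.

\smallskip
\emph{Case 1: both flows are rough and $\nu(\mathcal R)=1$.}
Fix $(x',y')\in\Gamma$ and put $b_n^X=b(X^{t_n}x,X^{t_n}x')$, $b_n^Y=b(Y^{t_n}y,Y^{t_n}y')$. By \eqref{eq:expansion} and \eqref{eq:match},
\[
 b_n^X\bigl(S_n^X+F^X_{X^{t_n}x}+o(1)\bigr)-b_n^Y\bigl(S_n^Y+F^Y_{Y^{t_n}y}+o(1)\bigr)=p_n^Y-p_n^X
\]
on subsets of $[0,1]$ whose measure tends to $1$. By Lemma~\ref{lem:linear}, the right side is a polynomial of bounded degree in the single variable $u_{X^{t_n}x}$. After division by $|b_n^X|+|b_n^Y|$ it is bounded on these subsets, so its coefficients are bounded.

Passing to the limit, we see that $\rho^XF^X_{\bar x}-\rho^YF^Y_{\bar y}$ is smooth for every accumulation point $(\rho^X:\rho^Y)$ of $(b_n^X:b_n^Y)$. Neither template is smooth. So there is only one ratio for which such a combination is smooth, and it is neither $0$ nor $\infty$. Thus $b_n^Y/b_n^X$ has a finite non-zero limit which does not depend on $(x',y')$. By \eqref{eq:jn}, there is a constant $c$ with $B_y(y')=cB_x(x')$ on $\Gamma$. We take $\xi=B_y^{-1}\circ(cB_x)$.

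\smallskip
\emph{Case 2: one of the flows is not rough, or $\nu(\mathcal R)=0$.}
Apply Lemma~\ref{lem:blowup} to both flows, obtaining $a_n^X,D^X$ and $a_n^Y,D^Y$. Assume that $a_n^X/a_n^Y\to c\in[0,\infty]$. If $c=0$, then \eqref{eq:match} gives $D^Y(y')=0$ for almost every $y'$, which is false. Similarly $c\neq\infty$. Hence
\begin{equation}\label{eq:DD}
 D^Y(y')=cD^X(x'),\qquad(x',y')\in\Gamma.
\end{equation}
Suppose that alternative (ii) holds for both flows. Then both are rough, so $\nu(\mathcal R)=0$. But by \eqref{eq:DD}, a non-constant polynomial in $u_{\bar x}$ equals a polynomial in $u_{\bar y}$ on $[0,1]$. This gives $(\bar x,\bar y)\in\mathcal R$, contrary to the choice of $K^*$.

So we may assume that (i) holds for $Y^t$. Take a compact arc $J'\subset\Ws(y)$ containing the $D^Y$-preimage of a neighborhood of $0$. Take an open arc $J\ni x$ which $cD^X$ maps into this neighborhood. By \eqref{eq:DD}, $cD^X(x')$ lies in the compact set $D^Y(J')$ for almost every $x'\in J$, hence for every $x'\in J$. We take $\xi=(D^Y|_{J'})^{-1}\circ(cD^X)$.
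\end{proof}

\subsection{Proofs of Theorems~\ref{thm:rigidity} and~\ref{thm:joinings}}

Let $\nu$ be a non-product ergodic joining. Translate it as in Lemma~\ref{lem:invariance}, and order the flows as in Proposition~\ref{prop:continuity}. We show that $C=\operatorname{supp}\nu$ is a correspondence. It is invariant under $G^t$ and $h_s$.

By a \emph{section} we mean a continuous map $\xi$ from a non-empty open subset of $M$ to $N$ such that $\xi(z)\in\Psi(z)$ almost everywhere. The formula
\[
 \xi(h_sX^tx')=h_sY^t\xi(x')
\]
extends the map of Proposition~\ref{prop:continuity} to a section on a product box. If $\xi$ is a section, then so is $h_s\xi h_{-s}$.

Let $n(z)$ be the number of distinct values which sections take at $z$. This function is lower semicontinuous and at most $\ell$. It is also $h_s$-invariant, so it is constant by minimality. The graph of a section has positive $\nu$-measure, so its $h_s$-saturation has full measure. Therefore $n\equiv\ell$. Thus near every point of $M$ there are $\ell$ sections with disjoint graphs, and these graphs carry $\nu$. It follows that $C\to M$ is an $\ell$-fold covering. By ergodicity, $C$ is connected. So $G^t|_C$ is admissible for the smooth structure lifted from $M$, and $\nu=\mu_C$.

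Next we claim that the projection $q\colon C\to N$ is locally injective. Otherwise there are $z_n\neq z_n'$ with $d(z_n,z_n')\to0$ and $q(z_n)=q(z_n')$. Then $q(h_sz_n)=q(h_sz_n')$ for all $s$. By Lemma~\ref{lem:slow}(a), either $z_n'\in\Wu(z_n)$ for some $n$, or the horocycles first reach distance $\delta_1$ at times $L_n\to\infty$, and Lemma~\ref{lem:slow}(b) applies. Either way we find $z\in C$ and $c\neq0$ with $q(z)=q(h_cz)=h_cq(z)$. This is impossible, since $h_s^Y$ has no periodic orbits. By invariance of domain and compactness, $q$ is a finite covering. This proves Theorem~\ref{thm:joinings}.

Now let $\varphi$ be as in Theorem~\ref{thm:rigidity}. The lift of $\mu_Y$ to the graph of $\varphi$ is a non-product ergodic joining, hence a translate of some $\mu_C$. As $\mu_C$ is $h_s$-invariant, we can take the translation to be $h_c^X$ on $M$ and the identity on $N$. The conditional measures over $N$ are point masses, so $C\to N$ has degree one. Thus $C$ is the graph of a covering map $\psi\colon N\to M$ with the stated properties. If $\varphi$ is invertible, then $C\to M$ has degree one as well. This proves Theorem~\ref{thm:rigidity}.

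\section{Proof of Theorem~\ref{thm:products}}

\subsection{Pairwise independence}

The next argument, which moves one coordinate at a time, is in the spirit of Ryzhikov's work on joinings of flows.

\begin{lemma}\label{lem:pairwise}
An ergodic joining $\nu$ on $M_1\times\dots\times M_k$ whose two-fold marginals are product measures is the product measure.
\end{lemma}

\begin{proof}
We may assume that $k\geq3$ and, by induction, that every marginal on $k-1$ factors is the product measure. Suppose that $\nu$ is not. Apply Lemma~\ref{lem:finite} with $Z=M_1\times\dots\times M_{k-1}$ and $N=M_k$. Let
\[
 H=\bigl\{(t,c):(h_t\times\id\times\dots\times\id\times h_c)_*\nu=\nu\bigr\},
\]
a closed subgroup of $\R^2$. The flow $h_t$ in the first coordinate preserves the product measure on $Z$. So part (c) of the lemma shows that $H$ projects onto the $t$-axis, and part (a) shows that the projection is injective. Hence $H=\{(t,at):t\in\R\}$ for some $a$.

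If $a=0$, unique ergodicity makes the first coordinate independent of the others, and $\nu$ is the product. If $a\neq0$, condition on the middle coordinates. The conditional measures on $M_1\times M_k$ are invariant under $h_t\times h_{at}$. Their average is $\mu_{X_1}\times\mu_{X_k}$, which is ergodic for this flow by mixing. So they all equal their average, and again $\nu$ is the product. This is a contradiction.
\end{proof}

\subsection{Orbits near a correspondence}

Let $C\subset M\times N$ be a correspondence between two admissible flows. For $r\in[0,\infty]$ let $C(r)$ be the union of the sets $(\id\times h_c)C$ over real $c$ with $|c|\leq r$. The following lemma plays the role of the avoidance principle of Dani and Margulis.

\begin{lemma}\label{lem:avoid}
There are only countably many correspondences $C\subset M\times N$. Given one of them, $r<\infty$ and $\eps>0$, there is an open set $U\supset C(r)$ such that every forward $h_s$-orbit which visits $U$ with upper density greater than $\eps$ lies in $C(\infty)$.
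\end{lemma}

\begin{proof}
A correspondence of degree $\ell$ over $M$ is a continuous map $\Psi$ from $M$ to the $\ell$-point subsets of $N$. Such maps form a separable space. If $\Psi_j\to\Psi$, then $\mu_{C_j}=\mu_C^{c_j}$ for large $j$ by Lemma~\ref{lem:finite}(c). Invariance under $G^t$ and Lemma~\ref{lem:finite}(a) force $c_j=0$. So correspondences are isolated, and there are countably many.

Take $\delta'$ from Lemma~\ref{lem:slow}(c) for $\eps/\ell$ and $\delta_1$, and put $U_0=\{(x,y):d(y,\Psi(x))<\delta'\}$. Suppose that the orbit of $(x,y)$ visits $U_0$ with upper density greater than $\eps$. Then for some $y'\in\Psi(x)$ we have $d(h_sy,h_sy')<\delta'$ with upper density greater than $\eps/\ell$. By Lemma~\ref{lem:slow}, $y\in\Wu(y')$, that is, $(x,y)\in C(\infty)$. The map $G^t$ preserves $C(\infty)$ and upper densities of visits. So $U=G^tU_0$ has the same property, and it contains $C(r)$ for large $t$.
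\end{proof}

We prove Theorem~\ref{thm:products} by induction on $k$. The case $k=1$ is unique ergodicity. Suppose that some pair $(x_i,x_j)$, $i\neq j$, lies in $C(\infty)$ for a correspondence $C\subset M_i\times M_j$. Translate $x_j$ so that the pair lies in $C$, and replace $M_i\times M_j$ by the single factor $C$. This factor carries an admissible flow, and compositions of finite coverings are finite coverings. So the inductive hypothesis gives the result.

Otherwise, let $\nu$ be a limit of the empirical measures of $x$. By Lemma~\ref{lem:avoid}, its two-fold marginals give no mass to the countably many sets $C(\infty)$. By Theorem~\ref{thm:joinings}, almost every ergodic component of $\nu$ is pairwise independent. By Lemma~\ref{lem:pairwise}, $\nu$ is the product measure. So the orbit of $x$ equidistributes for the product measure, and in particular it is dense. The last assertion of the theorem follows because every ergodic measure has a generic point.

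\section{Applications}

\subsection{Geodesic flows}

\begin{proof}[Proof of Corollary~\ref{cor:surfaces}]
Scale the metrics to have entropy one. By Theorem~\ref{thm:products}, it suffices to show that a correspondence $C\subset T^1S_1\times T^1S_2$ produces isometric finite covers. The image $\Gamma_i$ of $\pi_1(C)$ in $\pi_1(S_i)$ has finite index. The kernel is central and $\Gamma_i$ has trivial center, so both kernels equal the center of $\pi_1(C)$. This gives an isomorphism $\Gamma_1\to\Gamma_2$.

Each closed geodesic of the surface covering $S_1$ with group $\Gamma_1$ has an iterate which lifts to a periodic orbit in $C$. This orbit projects to a closed geodesic of the same length in the corresponding conjugacy class of $\Gamma_2$. So the two covering surfaces have the same marked length spectrum. They are isometric by the theorem of Otal and Croke~\cite{Otal,Croke}.
\end{proof}

\subsection{The M\"obius function}

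\begin{proof}[Proof of Corollary~\ref{cor:mobius}]
By the prime number theorem we may assume that $f$ is real with mean zero. We use the criterion of K\'atai and Bourgain--Sarnak--Ziegler~\cite{Katai,BSZ}: a bounded real sequence $(a_n)$ is orthogonal to $\operatorname{Mob}$ if
\[
 \limsup_{L\to\infty}\Bigl|\frac1L\sum_{n\leq L}a_{pn}a_{qn}\Bigr|\longrightarrow0
\]
as the distinct primes $p,q$ tend to infinity.

By Theorem~\ref{thm:products}, the point $(x,X^{-t}x)$ is generic for a self-joining $\nu_t$ which is mixing. It is therefore generic for every time-$p$ map as well. Put
\[
 \Phi(t)=\int f(z)f(X^tw)\,d\nu_t(z,w).
\]
Then $\frac1L\sum_{n\leq L}f(h_{pn}x)f(h_{qn}x)\to\Phi(\log(q/p))$. It suffices to show that $\{t:|\Phi(t)|\geq\eps\}$ is finite for every $\eps>0$.

The spectral measure of $f$ for $h_s$ has no atom at $0$, and that of $f\circ X^t$ is its dilate by $e^t$. As $|t|\to\infty$, these two measures become concentrated on disjoint sets. Hence $\Phi(t)\to0$.

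So if the set is infinite, it contains distinct numbers $t_n$ converging to some $t$. Assume that $\nu_{t_n}\to\nu$. The integral of $f(z)f(X^tw)$ against $\nu$ is non-zero, so $\nu$ is not the product measure. By Theorem~\ref{thm:joinings} and countability, $\nu(C(r))>0$ for some correspondence $C$ and some finite $r$. Lemma~\ref{lem:avoid} then gives $(x,X^{-t_n}x)\in C(\infty)$ for all large $n$. Hence infinitely many of the points $X^{-t_n}x$ lie on one strong unstable leaf. This leaf is preserved by $X^{-\tau}$ for arbitrarily small $\tau>0$. By contraction, $X^t$ has periodic orbits of arbitrarily small period, which is impossible.
\end{proof}

\end{document}
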